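\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cW{\mathcal{W}}
\newcommand\eps{\varepsilon}
\newcommand\ls{\lesssim}
\newcommand\dist{\operatorname{dist}}
\newcommand\TV{\operatorname{TV}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Dense cosine polynomials with few zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ju\v{s}kevi\v{c}ius and Sahasrabudhe, and independently Konyagin, found sums of $N$ distinct cosines with $O((N\log N)^{2/3})$ zeros in a period. We show that if the frequencies must lie in $\{1,\dots,N+m\}$, then the least possible number of zeros has order exactly $N/m$, for every $1\le m\le N/(\log N)^C$. In particular, almost all of an interval can give just $(\log N)^{O(1)}$ zeros. We obtain the same polylogarithmic bound for cosine polynomials whose coefficients take any two prescribed values, and for reciprocal Littlewood polynomials of even degree.
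\end{abstract}
\maketitle

\section{Introduction}

Problem 22 in Littlewood's collection \cite{Lit} asks how few real zeros the polynomial
\[ f_A(x)=\sum_{a\in A}\cos(ax) \]
can have when $A$ consists of $N$ positive integers, and suggests an answer close to $N$. Write $Z(f)$ for the number of zeros of $f$ in a period, with multiplicity. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} refuted the suggestion by achieving $Z(f_A)=O(N^{5/6}\log N)$. Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS} and Konyagin \cite{Kon} lowered this to $O((N\log N)^{2/3})$. These examples arise by deleting frequencies from an interval. Our first theorem determines how much can be gained from a given number of deletions.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all integers $1\le m\le N$,
\[ c\,\frac Nm\le \min\big\{Z(f_A): A\subseteq\{1,\dots,N+m\},\ |A|=N\big\}\le C\,\frac Nm+C(\log N)^C . \]
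\end{theorem}

Thus the minimum is $\Theta(N/m)$ whenever $m\le N/(\log N)^C$, and at the end of this range it is polylogarithmic. For unrestricted $A$, Erd\'elyi \cite{Erd} and Sahasrabudhe \cite{Sah} proved that the number of zeros must tend to infinity, and Bedert \cite{Bed} obtained the lower bound $(\log\log N)^{1-o(1)}$.

Let $D_n(x)=\sum_{k=0}^n\cos kx$, and let $\cF_{n,m}$ be the family of all $D_n-g$ with $g$ a $\{0,1\}$-cosine polynomial of degree at most $m$. By \cite{JS}, the \emph{mean} of $Z$ over $\cF_{n,m}$ has order $nm^{-1/2}\log m+m$. The \emph{minimum} is quite different.

\begin{theorem}\label{thm:family}
If $n$ is sufficiently large and $2\le m\le n/2$, then
\[ c\Big(\frac nm+\log n\Big)\le\min_{f\in\cF_{n,m}}Z(f)\le C\,\frac nm(\log m)^C. \]
\end{theorem}

The construction does not need $0$ to be an allowed coefficient.

\begin{theorem}\label{thm:two}
Let $\alpha\ne\beta$ be real. For every $n\ge2$ there are $c_0,\dots,c_n\in\{\alpha,\beta\}$ with
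\[ Z\Big(\sum_{k=0}^n c_k\cos kx\Big)=O_{\alpha,\beta}\big((\log n)^C\big). \]
There is also a reciprocal polynomial of degree $2n$ with all coefficients $\pm1$ and $O((\log n)^C)$ zeros on the unit circle.
\end{theorem}

For coefficients $\pm1$ the number of zeros cannot remain bounded \cite{Bed2}. The upper bounds in all three theorems come from one statement about the set
\[ \cE_B(g)=\{x\in\R/2\pi\Z: |g(x)\sin(x/2)|\le B\}, \]
on which a Dirichlet kernel is able to cancel $g$.

\begin{theorem}\label{thm:env}
There is an absolute constant $C$ with the following property. For $B\ge1$ and $m\ge m_0(B)$ there is a set $S\subseteq[1,m(\log m)^C]$ of $O_B(m)$ integers such that $\cE_B(f_S)$ is a union of at most $(\log m)^C$ intervals, of total length $O(1/m)$.
\end{theorem}

Our one deep input is the existence of ultraflat Littlewood polynomials, from a recent preprint of OpenAI \cite[Theorem 1]{OAI}. We apply it only at bounded lengths.

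\begin{theorem}[\cite{OAI}]\label{thm:flat}
For every $\eps>0$ and all sufficiently large $Q$ there are signs $\eps_a=\pm1$ with $(1-\eps)\sqrt Q\le|\sum_{a=0}^{Q-1}\eps_ae^{ia\theta}|\le(1+\eps)\sqrt Q$ for all real $\theta$.
\end{theorem}

The exponent $C$ that we obtain is large and not explicit. We do not determine the order of the minimum in Littlewood's unrestricted problem, nor the correct power of the logarithm in Theorem~\ref{thm:family}.

\subsection{Sketch of the proof of Theorem~\ref{thm:env}}
Most of $S$ is a union of a few long progressions with a common difference $K=(\log m)^{O(1)}$. At distance $t$ from a point $2\pi j/K$, which we call a \emph{pole}, such a sum looks like $h(j,t)/t$, where $h$ is an exponential sum over the ends of the progressions. Distant ends contribute rapidly oscillating noise, which by Parseval's identity cannot be small at all poles. In Section~\ref{sec:noise} we instead arrange that, wherever the noise is large, it hardly ever changes sign. At the remaining poles a flat polynomial keeps $h$ away from zero (Section~\ref{sec:poles}). A separate, sparse polynomial dominates between the poles (Section~\ref{sec:away}).

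The passage from $g$ to $D_n-g$ is due to \cite{BEFL}, and we follow \cite{JS} in counting zeros through the length and the number of components of a set like $\cE_B(g)$. Random rounding of sparse cosine series is familiar from work on non-negative polynomials with integer coefficients \cite{Odl,BK}. Repairing a polynomial on its bad intervals by bumps with well-chosen signs is an idea from \cite{BBMST}. Our one-sided functions are variants of Riesz products, and an auxiliary high-dimensional torus is also used, in a different way, in \cite{OAI}.

\section{Splitting a flat polynomial}\label{sec:split}

Until Section~\ref{sec:final}, $m$ is large and $L=\log m$. The notation $X\ls Y$ means $X=O(Y)$. A quantity is \emph{polylogarithmic} if it is at most a fixed power of $L$. Exponents in conclusions may depend on exponents in hypotheses, but never on $B$. We write $\TV$ for total variation and $\Z_n=\Z/n\Z$. On a finite abelian group, $\hat f(\xi)=\E_yf(y)\xi(y)$, and the dual group is written additively.

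By Hoeffding's inequality, given at most $m^3$ sums $\sum_i\pm c_i$ involving the same signs, we can choose the signs to make each sum $O((L\sum_i|c_i|^2)^{1/2})$. We also use the following form of Bernstein's inequality, justified in the appendix.

\begin{fact}\label{fact:B}
Let $X_1,\dots,X_r$, with $r\le m^3$, be independent random functions on $[-2\pi,2\pi]$ with $|X_i|\le b$ and $|X_i'|\le bm^3$. Suppose that their variances sum to at most $v$ at every point of a set $T$. Then, with probability at least $1-m^{-10}$, we have $|\sum_i(X_i-\E X_i)|\ls\sqrt{Lv}+Lb$ throughout $T$.
\end{fact}

The next lemma writes a nearly flat polynomial as a signed sum of pieces whose Fourier transforms are concentrated on a small set.

\begin{lemma}\label{lem:split}
Let $0<\omega\le\eta\le1/L$, with $1/\omega$ polylogarithmic, and let $\kappa\in\{0,\frac12\}$. There are a polylogarithmic integer $q\ge\omega^{-2}$, a prime $q'\in[5q,10q]$, a set $u\subseteq[1,2q]$ of $q$ consecutive elements of $\kappa+\Z$, a partition $u=\bigcup_xu_x$ and signs $\pi_x$ with the following properties. Put
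\[ U_x(\theta)=\sum_{n\in u_x}e^{in\theta},\qquad \Pi=2\Re\sum_x\pi_xU_x. \]
Then $|\Pi|\le L\sqrt q$, and if $\theta$ is uniform either on $[0,2\pi]$ or on $\{2\pi j/q':0\le j<q'\}$, then
\[ \mathbb P\big(|\Pi(\theta)|\le\eta\sqrt q\big)\ls L\eta,\qquad \E\Big(\sum_x|U_x(\theta)|^2\Big)^{1/2}\ls\omega\sqrt q. \]
\end{lemma}

\begin{proof}
Let $k=O(\log L)$ be least with $(3/4)^k\le\omega$. Choose a constant $\eps\le1/100$ with $(1\pm\eps)^k\in[1/L,L/2]$. Let $P$ be the polynomial of Theorem~\ref{thm:flat}, with $Q$ a large constant, and put $D(\theta)=\sum_{a<Q}e^{ia\theta}$ and $q=Q^k$. For $x\in\{\pm1\}^k$ let $\pi_x=\prod_ix_i$, and provisionally let $u_x$ consist of the $n\in[0,q)$ whose base $Q$ digits satisfy $\eps_{n_i}=x_i$. Then $U_x(\theta)=\prod_{i<k}\frac12(D+x_iP)(Q^i\theta)$, so
\[ \sum_x\pi_xU_x=\prod_{i<k}P(Q^i\theta),\qquad \sum_x|U_x|^2=\prod_{i<k}\frac{|D|^2+|P|^2}{2}(Q^i\theta). \]
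The first product has modulus between $\sqrt q/L$ and $L\sqrt q/2$. The maxima of $(|D|+|P|)/\sqrt{2Q}$ on $Q$ equal arcs have mean at most $1.01/\sqrt2+O(Q^{-1/2}\log Q)\le3/4$. Hence $(\sum|U_x|^2)^{1/2}$ has a majorant of mean at most $(3/4)^k\sqrt q$ which is constant on $q$ equal arcs. This gives the last assertion for both distributions.

Now translate all the $u_x$ by a uniformly random $a\in\kappa+\{1,\dots,q\}$. For fixed $\theta$, two values of $a$ giving $|\Pi(\theta)|\le\eta\sqrt q$ differ by an integer $b$ with $\dist(b\theta/\pi,\Z)\le L\eta$. For $0<|b|<q$ this has probability $O(L\eta)$ under either distribution of $\theta$. So some $a$ works for both.
\end{proof}

\section{Away from the poles}\label{sec:away}

In this section we build a sparse polynomial that is small very close to $2\pi\Z$ and large almost everywhere else. Put $\|\theta\|=\dist(\theta,2\pi\Z)$.

\begin{prop}\label{prop:away}
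Let $J\ge L^{10}$ be a polylogarithmic integer. There are $\theta_1\in(0,1/J]$ and a symmetric set $S\subseteq\frac12\Z\setminus\{0\}$ of at most $L^C$ numbers, each of modulus at most $mL^C$, such that $P(\theta)=\sum_{n\in S}e^{in\theta}$ satisfies
\[ |P(\theta)|\le\frac1{J\|\theta\|}\quad\text{if }\|\theta\|<\theta_1,\qquad |P(\theta)|\ge\frac J{\|\theta\|}\quad\text{if }\|\theta\|\ge\theta_1, \]
unless $\theta$ lies, modulo $2\pi$, in one of at most $L^C$ intervals of total length at most $1/m$.
\end{prop}

We first show how to approximate a step function using coefficients that can serve as probabilities. Let $F_d$ be the Fej\'er kernel, with coefficients $(1-|n|/d)_+$. If $\Phi$ is constant within distance $r$ of $\theta$, then
\begin{equation}\label{eq:fejer}
|\Phi*F_d(\theta)-\Phi(\theta)|\ls\|\Phi\|_\infty/(dr).
\end{equation}

\begin{lemma}\label{lem:box}
Let $0<a\le1\le\rho$ and $1\le d\le m^2$. Suppose that non-overlapping intervals $I\subseteq[0,\pi]$ have heights $\phi_I$ with
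\[ L^2\sum_I\phi_I^2|I|^2\le a^2,\qquad L^2\sum_I\phi_I^2\le\rho^2. \]
Then there are an even function $\Phi$, equal to $\pm\phi_I$ on each $I$ and to zero elsewhere in $[0,\pi]$, and even real sequences with $|c_n|\le e_n\le a$, vanishing for $|n|>4d$, such that $\sum c_ne^{in\theta}=\Phi*F_d$, while $E=\sum e_ne^{in\theta}$ satisfies
\[ 0\le E(\theta)\ls a/\|\theta\|,\qquad E(0)+\TV(E)\ls\rho L. \]
\end{lemma}

\begin{proof}
Choose the signs so that $|c_n|\ls L^{-1/2}\min(a,\rho/|n|)$ for all $|n|\le d$. Take
\[ E=CL^{-1/2}\sum_N\min(a,\rho/N)F_N, \]
where $N$ runs over the powers of two in $[\min(\rho/a,2d),4d]$. For $|n|\le d$, the least such $N\ge2|n|$ already gives $e_n\ge|c_n|$. The weights sum to $O(aL^{-1/2})$. The other claims follow from $0\le F_N\ls1/\|\theta\|$ and $F_N(0)+\TV(F_N)\ls N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:away}]
Put
\[ a=J^{-2},\quad\eta=J^{-4},\quad T=J^{24},\quad\Lambda=J^{400},\quad\tau=J^5\Lambda^2,\quad d=T^2\tau. \]
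Apply Lemma~\ref{lem:split} with $\omega=\Lambda^{-100}$ and $\kappa=\frac12$, and set
\[ \nu=\eta\Lambda\sqrt q,\quad H=4L\Lambda\sqrt q,\quad\rho=\nu^2/J,\quad\theta_1=(J^3\sqrt d\,q)^{-1}. \]
Let $d'=\lceil mL^{C'}\rceil$. The large constant $C'$ matters only in Step 4.

\emph{Step 1: the half-integer frequencies.} Apply Lemma~\ref{lem:box}, with degree $d$ and with $2L\Lambda\sqrt\tau$ in place of $\rho$, to $\tau$ equal intervals filling $[0,\pi]$, all of height $2\Lambda$. We obtain $c_n,e_n$, their sum $E_0=\sum e_ne^{in\theta}$, and $G=\Phi*F_d$. We have $|G|\le2\Lambda$, and by \eqref{eq:fejer}, $|G(q'\theta)|\ge\Lambda$ outside
\[ U=\{\theta:\dist(\tau q'\theta/\pi,\Z)\le1/T\}. \]
For each $n\in\Z$ and each $x$, independently, put the sets $\pm(nq'+u_x)$ into $S$ with probability $e_n+\pi_xc_n$. All these sets are disjoint. The resulting even polynomial $p$ has degree $O(dq)$, satisfies $p(\theta+2\pi)=-p(\theta)$, and has mean
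\[ \Pi(\theta)G(q'\theta)+2E_0(q'\theta)\Re\sum_{n\in u}e^{in\theta}. \]
Write $p=\Pi(\theta)G(q'\theta)+\Gamma$. By Lemma~\ref{lem:split}, $\E\|\Gamma\|_1\ls\omega\sqrt{dq}+d\log q$. By Fact~\ref{fact:B}, $|p-\E p|\ls q\sqrt{Ld}$ with high probability. We may therefore fix $p$ with
\begin{equation}\label{eq:p}
\|\Gamma\|_1\le\Lambda^{-90}\sqrt q,\qquad |p(\theta)|\ls a/\theta\quad(0<\theta\le\theta_1).
\end{equation}

\emph{Step 2: covering $U$.} In the variable $T\theta$, the set $U$ meets $[0,\pi]$ in $n_1+1$ intervals of length at most $2\pi/(n_1T)$, where $n_1=\tau q'/T\asymp J^{-19}\Lambda^2q$. Give them height $H$. Lemma~\ref{lem:box} applies with $a,\rho,d'$ and yields $\Phi_1,E_1$. Put
\[ \Psi_\pm=\pm\Pi(\theta)G(q'\theta)+\Phi_1(T\theta),\qquad\Gamma_\pm=\pm\Gamma+E_1(T\theta),\qquad R_\pm=\Psi_\pm+\Gamma_\pm. \]
On $U$ we have $|\Psi_\pm|\ge H/2$, and elsewhere $\Lambda|\Pi|\le|\Psi_\pm|\le2\Lambda|\Pi|$. Also $\|\Gamma_\pm\|_1\ls\Lambda^{-90}\sqrt q$, and Bernstein's derivative inequality in $L^1$ gives $\TV(\Gamma_\pm)\ls dq\|\Gamma\|_1+T\rho L\le q\nu$.

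\emph{Step 3: covering the remaining small values.} Let $\nu(\theta)=\max(\nu,J^2/\theta)$. We claim that there is a step function $\phi\ge0$ on $[\theta_1,\pi]$, with polylogarithmically many steps $I$, such that
\begin{equation}\label{eq:phi}
\big||R_\pm(\theta)|-\phi(\theta)\big|\ge\frac{\nu(\theta)}2,\qquad\sum_I\phi_I^2\ls J^{-4}\nu^4,\qquad\int\phi^2\ls L\eta\nu^2.
\end{equation}

Cut $[J^2/\nu,\pi]$ into $O(q)$ intervals on which both $\Gamma_\pm$ oscillate by at most $\nu/4$ and $|\Pi|-\eta\sqrt q$ does not change sign. Call an interval \emph{quiet} if both $|\Gamma_\pm|\le\nu/2$ throughout it. On a quiet interval take $\phi=0$ if $|\Pi|\ge\eta\sqrt q$, and $\phi=3\nu$ otherwise. The first condition in \eqref{eq:phi} then holds by Step 2.

The other intervals have total length at most $\Lambda^{-90}$. The variation of $\Psi_\pm$ on any interval $I$ is $O(H(1+dq|I|))$. So these intervals can be cut into $O(qH/\nu)=O(qL/\eta)$ pieces on which both $R_\pm$ oscillate by at most $\nu$. On such a piece, each of $R_\pm$ rules out at most one of the values $0,3\nu,6\nu$, and we let $\phi$ be a remaining value. So far $\sum\phi_I^2\ls\nu^2qL/\eta$ and, by Lemma~\ref{lem:split}, $\int\phi^2\ls L\eta\nu^2$.

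Split $[\theta_1,J^2/\nu]$ into dyadic ranges $[t,2t]$. Cut each into pieces on which both $R_\pm$ oscillate by at most $J^2/t$, and choose $\phi\in\{0,3J^2/t,6J^2/t\}$ in the same way. This adds $O(J^4/\theta_1)\le\eta\nu^2$ to $\int\phi^2$. To $\sum\phi_I^2$ it adds at most a constant times
\[ \frac{J^4}{\theta_1^2}+\sum_\pm\int_{\theta_1}^\pi\frac{J^2}\theta|dR_\pm|
\ls\frac{J^4}{\theta_1^2}+J^2\Big(\frac{\|p'\|_2}{\sqrt{\theta_1}}+\frac H{\theta_1}+H\tau qL+\frac{T\rho L}{\theta_1}\Big). \]
Here we used $R_\pm=\pm p+(\Phi_1+E_1)(T\theta)$. Since $\|p'\|_2\ls(dq)^{3/2}$, the right side is $O(J^{97}\Lambda^{7/2}q^2)$, which is less than $J^{-4}\nu^4$. This proves the claim.

\emph{Step 4: the integer frequencies.} Subdivide the steps of $\phi$ into lengths at most $1/(J\nu^2)$. Now $\sum\phi_I^2|I|^2\ls LJ^{-5}$ and $\sum\phi_I^2\ls LJ^{-3}\nu^4$, so Lemma~\ref{lem:box} applies with $a,\rho,d'$ and yields $\Phi_2,E_2$. The coefficients of
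\[ (\Phi_1*F_{d'}+E_1)(T\theta)+(\Phi_2*F_{d'}+E_2)(\theta) \]
lie in $[0,4a]$ and sum to $O(\rho L)$. Use them as probabilities for putting the pairs $\pm n$, $n\ge1$, into $S$. By Fact~\ref{fact:B} we may assume that the error is uniformly $O(L\sqrt\rho)=o(\nu)$. In particular $|S|$ is polylogarithmic.

Discard equal intervals, of total length $1/m$, around the jumps of $\Phi_1(T\theta)$ and $\Phi_2$. If $C'$ is large, \eqref{eq:fejer} shows that, for all other $\theta\in[0,\pi]$, the values $P(\theta)$ and $P(\theta+2\pi)$ are $R_\pm+\Phi_2+E_2+o(\nu)$. For $\theta\ge\theta_1$ they have modulus at least $\nu(\theta)/4\ge J/\theta$, by \eqref{eq:phi}. For $\theta<\theta_1$ they are $O(a/\theta)$, by \eqref{eq:p} and because $H\le a/\theta_1$. As $P$ is even and $4\pi$-periodic, we are done.
\end{proof}

\section{One-sided noise}\label{sec:noise}

A \emph{path} is a function $a:\R\to\R$ of bounded variation which is constant near $+\infty$ and near $-\infty$. For a path, and for a family $(a_y)_{y\in H}$ of paths indexed by a finite abelian group, write
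\[ \tilde a(t)=\int e^{ist}\,da(s),\qquad\tilde a(\xi,t)=\E_y\,\xi(y)\tilde a_y(t). \]
A function is \emph{one-sided} if it is a complex constant times a non-negative function.

The result of this section takes a random path $W$ and spreads it over a group $H$. It also supplies a second family $b$ which, at almost all non-trivial characters, is one-sided and much larger.

\begin{prop}\label{prop:noise}
Let $J\ge L^{10}$ be polylogarithmic. There are polylogarithmic integers $M_0$ and $M\ge(JM_0)^{10}$ such that the following holds for every polylogarithmic power of three $D\ge M^{10}$.

Let $W$ be a random $\{0,1\}$-valued path with at most $J$ jumps, all in $[-m^2,m^2]$. Let $\mu\in[\mu_0,2\mu_0]$ be independent of $W$, where $0<\mu_0\le m^2$. Put
\[ \rho(t)=\E e^{i\mu t},\qquad\rho^*(t)=\max_{1\le l\le M}|\rho(lt)|, \]
the maximum being over integers, and call $t\in[-1,1]$ \emph{generic} if $|t|\ge M/\mu_0$ and $\rho^*(t)\le1/M$. Then there are a product $H$ of cyclic groups of odd orders at most $M$, and families $a,b$ on $H$ of $\{0,1\}$-valued paths with at most $M$ jumps, with these properties.
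\begin{enumerate}
\item Each $a_y$ is a value of $W$ translated to the right by at most $6M_0\mu_0$. Each $b_y$ is supported in $[-2M_0\mu_0,2M_0\mu_0]$, and $b_y\ne0$ for at most a proportion $1/J$ of the $y$.
\item Both transforms vanish outside a symmetric set $\Xi$ of at most $D^3$ characters, each non-trivial on $O(\log D)$ of the cyclic factors.
\item There are a random integer $\ell\in[M_0,3M_0]$ and $\lambda\in[0,1/J]$ such that, for $|t|\le1$,
\begin{align*}
\tilde a(0,t)&=\E\tilde W(t)\cdot\E\rho(\ell t)+O(D^{-2/5}),\\
\tilde b(0,t)&=\lambda\big(\rho(-M_0t)-\rho(M_0t)\big)+O(D^{-2/5}).
\end{align*}
\item Every non-zero $\xi\in\Xi$ has one of three types, the same for $\xi$ and $-\xi$.
\begin{itemize}
\item[(I)] $\tilde a(\xi,\cdot)=0$ and $\tilde b(\xi,\cdot)$ is one-sided.
\item[(II)] There is a sixth root of unity $\zeta$ such that, for generic $t$, we have $\tilde b(\xi,t)=i\zeta r(t)$ with $r(t)\ge J|\tilde a(\xi,t)|$.
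\item[(III)] For generic $t$ we have $|\tilde a(\xi,t)|+|\tilde b(\xi,t)|\le\eps_\xi$. Here $\eps_{-\xi}=\eps_\xi$, and $\sum\eps_\xi^2\le J^{-2}$ over this type.
\end{itemize}
\end{enumerate}
\end{prop}

We need three preparations. The first converts mean square bounds into uniform ones. If $\Phi$ is a Laurent polynomial whose exponents lie in an interval of length $n$, and $z$ is a random point of the unit circle with $|\E z^l|\le1/n$ for $1\le l\le n$, then
\begin{equation}\label{eq:equi}
\E|\Phi(z)|^2\le3\|\Phi\|_2^2,
\end{equation}
because no coefficient of $|\Phi|^2$ exceeds the constant one.

\begin{lemma}\label{lem:avg}
Let $H_0,H'$ be groups of polylogarithmic order. Let $X(y,t)$, $y\in H_0$, be a random function with $|X|\le b$ and $|\partial_tX|\le bm^3$, and suppose that $\E|\hat X(\xi,t)|^2\le v_\xi$ for $t\in T\subseteq[-1,1]$. Regard independent copies $(X_l)_{l\in H'}$ as a function on $H'\times H_0$. With high probability, its Fourier coefficients are bounded throughout $T$ by numbers whose squares sum to
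\[ O\Big(L\sum_\xi v_\xi+L^2b^2|H_0|/|H'|\Big). \]
\end{lemma}

\begin{proof}
The coefficient at $(\xi',\xi)$ is $\E_l\,\xi'(l)\hat X_l(\xi,t)$. Its mean is zero if $\xi'\ne0$, and has modulus at most $\sqrt{v_\xi}$ otherwise. By Fact~\ref{fact:B} it is within $O(\sqrt{Lv_\xi/|H'|}+Lb/|H'|)$ of its mean.
\end{proof}

Next let $Y=\Z_{29}$. Define $\epsilon(\pm2)=\pm1$, and $\epsilon(y)=0$ for other $y\in Y$. Let $Y_1$ consist of the non-zero squares together with the non-squares $\pm2$, and let $Y_0=Y\setminus Y_1$. Both sets are symmetric. A \emph{cell} in $Y^k$ is a product of $k$ sets, each equal to $Y_0$ or $Y_1$.

\begin{lemma}\label{lem:cell}
For a cell $I$ and integers $n_i$, each Fourier coefficient of $y\mapsto1_I(y)z^{\sum_i\epsilon(y_i)n_i}$ is a real one-sided function of $z$ on the unit circle.
\end{lemma}

\begin{proof}
It suffices to treat one coordinate. A character sum over $Y_0$ is a real constant. A character sum over the non-zero squares is $14$ or $(-1\pm\sqrt{29})/2$, so has modulus greater than $2$. The points $\pm2$ add a real number of modulus at most $2$.
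\end{proof}

Finally, we construct compactly supported paths which imitate a single jump at the origin.

\begin{lemma}\label{lem:blip}
Let $J'\ge L$ be polylogarithmic and $0<\mu_0\le m^2$. There are products $H_s,H_v$ of cyclic groups of odd orders $J'^{O(1)}$, a function $\varsigma:H_s\to\{0,\pm1\}$, and families $\beta^\pm$ on $H_s\times H_v$ as follows. Each $\beta^\pm_{s,v}$ takes values in $\{0,\varsigma(s)\}$, has $J'^{O(1)}$ jumps, and is supported in $(-\mu_0/2,\mu_0/2)$. Moreover:
\begin{enumerate}
\item if $\xi$ is non-trivial on $H_v$, then $\tilde\beta^\pm(\xi,\cdot)$ is one-sided;
\item $\tilde\beta^+(0,t)=-\tilde\beta^-(0,t)$ is real;
\item if $\xi$ is trivial on $H_v$ and $J'^C/\mu_0\le|t|\le1$, then $|\tilde\beta^\pm(\xi,t)\mp1_{\xi=0}|\le\eps'_\xi$, where $\sum(\eps'_\xi)^2\le1/J'$;
\item $|H_s|\le J'^{O(1)}$, and the transforms are supported on $J'^{O(1)}$ characters, each non-trivial on $O(\log J')$ factors.
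\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be least with $(27/29)^k\le J'^{-3}$. For $v\in\Z_5^k$ and $y\in Y^k$, with coordinates indexed by $0\le i<k$, put
\[ \Gamma(z,v)=\prod_{i:\,v_i=0}\big(z^{3^i}-1+z^{-3^i}\big),\qquad\tau(y)=3^k\sum_i\epsilon(y_i)3^i. \]
The exponents of $\Gamma$ lie in $(-3^k/2,3^k/2)$. By induction its non-zero coefficients read $1,-1,\dots,-1,1$ in order. Its Fourier coefficients in $v$ are products of factors $(3+w+\bar w)/5$ and $(w+\bar w-2)/5$, with $w=z^{3^i}$, so they are real and one-sided. Also $\|\E_v\Gamma\|_2^2=(11/25)^k$.

For $y\notin Y_0^k$ put $\kappa(y)=0$ if $\tau(y)\ne0$, and otherwise $\kappa(y)=\pm3^k$, with signs making $\kappa$ odd. Define
\[ \beta(z,y,v)=z^{\kappa(y)}-z^{\tau(y)}\Gamma(z,v),\qquad\varsigma(y)=\operatorname{sgn}(\tau(y)-\kappa(y)). \]
On $Y_0^k$ put $\beta=\varsigma=0$. The exponent $\kappa$ lies to one side of all the others, so the partial sums of the coefficients of $\beta$ lie in $\{0,\varsigma(y)\}$ and end at $0$. As $\varsigma$ is odd, the same holds for $-\beta(z,-y,v)$, which equals $-\overline{\beta(z,y,v)}$ on the unit circle. Since $\tau=0$ on a proportion $(27/29)^k$ of $Y^k$,
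\begin{equation}\label{eq:blip}
\E_y\|\E_v\beta-1\|_2^2\ls(27/29)^k+(11/25)^k\ls J'^{-3}.
\end{equation}

Take $H_s=\Z_{D'}\times Y^k$ with $D'=99^k$. Let $H_v$ have one factor $\Z_5^k$ for each pair $(l,I)$, where $l\in\Z_{D'}$ and $I$ is a cell. Choose independent uniform $\mu_l\in[\mu',2\mu']$, where $\mu'=\mu_0/(5\cdot9^k)$. At the point $(l,y,v)$ with $y\in I$, define the paths by
\[ \tilde\beta^+(t)=\beta(e^{i\mu_lt},y,v_{l,I}),\qquad\tilde\beta^-(t)=-\beta(e^{i\mu_lt},-y,v_{l,I}). \]
Then (2) is immediate. A character which is non-trivial on $H_v$ has coefficient zero unless it involves exactly one block $v_{l,I}$. In that case the term $z^\kappa$ drops out. What remains is a constant times a coefficient from Lemma~\ref{lem:cell} times a Fourier coefficient of $\Gamma$. This proves (1) and (4). For $|t|\ge20\cdot81^k/\mu_0$, inequality \eqref{eq:equi} applies to $z=e^{i\mu_lt}$. So (3) follows from \eqref{eq:blip} and Lemma~\ref{lem:avg}.
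\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
Choose a prime $R\equiv3\pmod4$ with $R\asymp J^5$, the least $d$ with $2^d\ge J^{10}$, and a prime $p\equiv1\pmod4$ in $[1000^d,2\cdot1000^d]$. Put $k=2000d$, $M_0=3^k+R$ and $M_1=p^2R^258^k$. Apply Lemma~\ref{lem:blip} with $J'=(JM_1)^{10}$, and let $M$ be about a sufficiently large fixed power of $J'$.

Since $\binom kd\ge2000^d$, there are distinct $d$-element sets $V_c\subseteq\{0,\dots,k-1\}$ indexed by $c\in\Z_p$. For $y\in Y^k$ let
\[ \tau_c(y)=\sum_{i\notin V_c}\epsilon(y_i)3^i. \]
A \emph{piece} is a pair $(c,I)$, where $I$ is a cell in the coordinates outside $V_c$. We use \emph{public} coordinates
\[ (c,e,y,s)\in H_0=\Z_p\times\Z_R\times Y^k\times H_s. \]
Every piece also receives its own \emph{private} coordinates $(r,v^+,v^-)\in\Z_R\times H_v^2$. Let $H_1$ be the group of all private coordinates.

\emph{One copy.} For one sample of $(W,\mu)$, define $a,b$ on $H_0\times H_1$ as follows. The path $a$ is $W$ translated by $\mu(2M_0+\tau_c(y)+r)$, where $r\in\{0,\dots,R-1\}$ belongs to the piece $(c,I)$ with $y\in I$.

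The path $b$ vanishes unless $e=0$. If $e=0$, start from the \emph{background} $1_{[-M_0\mu,M_0\mu]}$ when $\varsigma(s)=-1$, and from zero otherwise. If in addition $c$ is a non-zero square, go through all pieces $(c',I)$ for which $y\in I$, $\epsilon(y_i)\ne0$ for all $i\in V_{c'}$, and the private coordinate $r$ is non-zero. For each, add $\beta^\pm_{s,v^\pm}$ translated by $\mu\tau_{c'}(y)$, the sign being the Legendre symbol $\chi(r)$ modulo $R$.

The integers $\tau_{c'}(y)$ that occur are distinct, by uniqueness of balanced ternary expansions. Hence the added paths have disjoint supports inside $[-M_0\mu,M_0\mu]$, and $b$ is $\{0,1\}$-valued.

Put $z=e^{i\mu t}$. A character involving the private coordinates of two pieces, or both $v^+$ and $v^-$, has zero coefficients. We classify the remaining characters.

If $\xi$ involves some $v^\pm$, then $\tilde a=0$, and only one piece and one sign contribute to $\tilde b$. By Lemmas~\ref{lem:cell} and~\ref{lem:blip}(1), $\xi$ has type (I).

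Suppose that $\xi$ involves the coordinate $r$ of a piece $(c',I)$, but neither $s$ nor any $v^\pm$. Let $T(z)$ be the coefficient of $1_Iz^{\tau_{c'}}$ given by Lemma~\ref{lem:cell}, and $\mathcal Q$ the set of non-zero squares modulo $p$. By Lemma~\ref{lem:blip}(2),
\[ \tilde b(\xi,t)=\hat1_{\mathcal Q}(\xi_c)\cdot\frac1R\cdot\prod_{i\in V_{c'}}\hat1_{\{\pm2\}}(\xi_i)\cdot\hat\chi(\xi_r)\cdot T(z)\,\tilde\beta^+(0,t). \]
Here $\hat\chi(\xi_r)=\pm i/\sqrt R$ and the other factors are real. We have $|\hat1_{\mathcal Q}|\ge1/(4\sqrt p)$, and $\tilde\beta^+(0,t)\ge1/2$ for generic $t$. On the other hand $|\tilde a(\xi,t)|\le J|T(z)|/p$, and $\tilde a=0$ unless $\xi_i=0$ for all $i\in V_{c'}$. Thus
\[ |\tilde a|\le8JR^{3/2}(29/2)^dp^{-1/2}|\tilde b|\le|\tilde b|/J, \]
and $\xi$ has type (II).

All other non-zero characters will have type (III). At such a character, and at $\xi=0$, the added paths contribute exactly zero if $\xi_s=0$, because $\chi$ has mean zero. If $\xi_s\ne0$ they contribute at most $2M_1\eps'_{\xi_s}$ for generic $t$. The squares of these bounds sum to $O(M_1^3/J')$. The background and $a$ contribute to this type only at public characters. For the background, the sum of the squared suprema is at most $4/R$. The average of $\tilde a$ over $H_1$ is
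\[ \tilde W(t)\,z^{2M_0+\tau_c(y)}\cdot\frac1R\sum_{r<R}z^r. \]
By \eqref{eq:equi} and Parseval's identity, the second moments of its Fourier coefficients have bounds, uniform in generic $t$, which sum to at most $3J^2/R$.

\emph{Many copies.} Let $H'$ be the power of $\Z_3$ of order $D$, and take independent samples $(W_l,\mu_l)$, $l\in H'$. On $H=H'\times H_0\times H_1^{H'}$, at a point with first coordinate $l$, use the $l$th sample and the $l$th copy of $H_1$. Properties (1) and (2) hold by construction, and (3) follows from Fact~\ref{fact:B}.

A character involving only the $l$th copy of $H_1$ has its previous coefficients multiplied by $1/D$ and by a cube root of unity. There are $D^2$ such characters for each old one. So the types are preserved, as is the sum of squares for type (III). To the characters trivial on all copies of $H_1$ we apply Lemma~\ref{lem:avg}. Altogether, for type (III),
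\[ \sum\eps_\xi^2\ls L\big(J^2/R+M_1^3/J'\big)+L^2M^2|H_0|/D=o(J^{-2}). \]
Replacing $(\xi,t)$ by $(-\xi,-t)$ conjugates the transforms, so the bounds may be taken symmetric.
\end{proof}

\section{Near the poles}\label{sec:poles}

We now construct the long progressions.

\begin{prop}\label{prop:poles}
Let $B\ge1$ and $m\ge m_0(B)$. There are an even integer $K\in[L,L^C]$, a symmetric set $S\subseteq[-mL^C,mL^C]$ of $O_B(m)$ integers avoiding the classes $0,\pm1,K/2$ modulo $K$, a union $\cW$ of at most $L^C$ intervals of length at most $L^C/m$, and a set $\cW_0\subseteq\cW$ of measure $O(1/m)$, with the following properties. Put $F(x)=\sum_{n\in S}e^{inx}$, and let $x=2\pi j/K+t$ with $|t|\le\pi/K$. Then $|tF(x)|\le K$. If $|t|\le K^{-3}$, then
\[ |tF(x)|\ge K^{-2/3}\quad(j\not\equiv0,\ t\notin\cW),\qquad|tF(x)|\ge B\quad(j\equiv0,\ t\notin\cW_0). \]
\end{prop}

Call a family $f$ on $\Z_K$ \emph{symmetric} if $f_{-y}(s)=f_y(-s)$. Then $h=i\tilde f$ is real. Suppose that its paths are compactly supported and $\{0,1\}$-valued, with $O(M)$ jumps, and give them the value $0$ at jumps. Let $S=\{n:f_{n\bmod K}(n)=1\}$. Comparing geometric series with integrals gives
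\begin{equation}\label{eq:disc}
tF(2\pi j/K+t)=h(j,t)+O(KM|t|)\qquad(|t|\le\pi/K).
\end{equation}
So our task is to keep $h$ away from zero.

Fix $\eta=L^{-16}$, an even integer $J\asymp L^{200}$, an odd integer $P\asymp L^{10}$, and a prime $p\equiv3\pmod4$ with $p\asymp L^{40}$. Take $M_0,M$ from Proposition~\ref{prop:noise} and a power of three $D\asymp M^{200}$. Put $\Lambda=D^{11}$ and $G_0=\Z_{10}\times\Z_p$.

\subsection{The pole at the origin}
Let $B'$ be a large multiple of $B$, and let the integer $\tau$ be large in terms of $B'$. For $\nu\ge1$ with $2^\nu\le m$ put
\[ t_\nu=2^\nu/m,\qquad\tau_\nu=\tau\nu^6,\qquad\Delta_\nu=t_\nu/\tau_\nu,\qquad T_\nu=2\pi/\Delta_\nu. \]
Cut $[t_\nu,2t_\nu]$ into $\tau_\nu$ equal intervals. Let $\Phi_\nu$ be the even function equal to $\pm B'/t_\nu$ on them, with Rudin--Shapiro signs, and to zero elsewhere on $[0,\infty)$. Let $d_\nu(t)$ be the distance from $|t|$ to their endpoints. The exponential sum of the first $r$ Rudin--Shapiro signs is uniformly $O(\sqrt r)$ \cite{Rud}. Hence $w_\nu(s)=\frac1{2\pi}\int\Phi_\nu(t)e^{-ist}dt$ satisfies
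\[ |w_\nu(s)|+t_\nu^{-1}|w_\nu'(s)|\ls B'\tau_\nu^{-1/2}\min(1,T_\nu/|s|). \]

Fix a smooth even function $\psi$, non-increasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Let $k_\nu\ls\nu+\log\tau_\nu$ be least with $2^{k_\nu}T_\nu\ge m\tau_\nu^3$. For an index $g=(\nu,k)$ with $0\le k\le k_\nu$, put $n_g=2^kT_\nu$ and
\[ w_g(s)=w_\nu(s)\big(\psi(s/n_g)-1_{k>0}\,\psi(2s/n_g)\big). \]
There are $O(L^2)$ indices, and $n_g\le mL^{20}$. The function $\hat w_g(t)=\int w_g(s)e^{ist}ds$ is the convolution of $\Phi_\nu$ with a Schwartz kernel at scale $1/n_g$, of mean zero when $k>0$. Therefore
\begin{equation}\label{eq:local}
|t\hat w_g(t)|\ls B'(1+n_gd_\nu(t))^{-2}.
\end{equation}
The same bound, with $k=k_\nu$, holds for $|t(\Phi_\nu-\sum_k\hat w_{(\nu,k)})|$. Let $\cW_0$ consist of $[-2/m,2/m]$ and all $t$ with $d_\nu(t)\le1/(m\tau_\nu^2)$ for some $\nu$. It has measure $O(1/m)$, and
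\begin{equation}\label{eq:target}
\Big|t\sum_g\hat w_g(t)\Big|\ge B'-1\qquad(|t|\le1,\ t\notin\cW_0).
\end{equation}

Choose $\alpha_\nu\in P^{-1}\Z$ with $\alpha_\nu\asymp B'\tau_\nu^{-1/2}$ and $|w_g|\le2^{-k}\alpha_\nu$. For large $\tau$ we have $\sum_g\alpha_\nu\le1/4$. So there are disjoint symmetric sets $X_g\subseteq\Z_P$ of densities $2\alpha_\nu$.

We attach a random pair $(W,\mu)$ to each $g$. Cut $[-n_g,n_g]$ into $2^k$ blocks of length $2T_\nu$, and each block into $J/2$ equal parts. Let $w_g^\flat$ be obtained by averaging $w_g$ on each part. Choose a block and a threshold in $[-1,1]$, independently and uniformly. Let $W$ be the indicator of the points of that block at which $2^kw_g^\flat/\alpha_\nu$ exceeds the threshold. Thus
\[ 2\alpha_\nu\,\E W=w_g^\flat+2^{-k}\alpha_\nu1_{[-n_g,n_g]}. \]
Put $x_0=\lfloor2^k/(L^{10}M_0)\rfloor$ and $x_1=1/(L^{10}M_0t_\nu)$. Let $\mu$ be the sum of twenty independent copies of $T_\nu X+X'$, where $X$ is a uniform integer in $[x_0,2x_0]$ and $X'$ is independent and uniform on $[x_1,2x_1]$. Then $\mu_0=20(T_\nu x_0+x_1)$ satisfies $n_g/M\le\mu_0\le n_g/(6M_0)$, and
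\[ |\rho(t)|^{1/20}\ls\min\Big(\frac1{x_1|t|},\ \frac1{(x_0+1)T_\nu\dist(t,\Delta_\nu\Z)}\Big). \]
Consequently, for $0<\delta\le1$,
\begin{equation}\label{eq:cover}
\{t:\rho^*(t)\ge\delta\}\text{ is covered by }O(M^3\delta^{-1/10})\text{ intervals of length }1/n_g.
\end{equation}
In particular, $O(M^4)$ such intervals cover the non-generic $t$.

Proposition~\ref{prop:noise} supplies $H_g,\Xi_g,a^g,b^g$, with all jumps in $[-2n_g,2n_g]$. For $M_0\le\ell\le3M_0$ we have
\[ |1-\rho(\ell t)|\ls L^{-10}(1+n_gd_\nu(t)),\qquad|t\rho(\ell t)|\ls L^{10}t_\nu. \]
Also $\|w_g^\flat-w_g\|_1\ls T_\nu^2t_\nu/J$. By \eqref{eq:local} and part (3) of that proposition,
\begin{equation}\label{eq:mean}
2i\alpha_\nu\big(\tilde a^g(0,t)+\tilde b^g(0,t)\big)=t\hat w_g(t)+O(\alpha_\nu+L^{-9})\qquad(|t|\le1).
\end{equation}

We apply Proposition~\ref{prop:noise} once more, with an index denoted $*$. Here $n_*=m$, $W=1_{(-\infty,m]}$, and $\mu$ is the sum of twenty independent uniform numbers in $[m/M,2m/M]$. The bounds on $\mu_0$ and \eqref{eq:cover} hold for this index too.

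\subsection{Transfer to a cyclic group}
Let $H=\Z_P\times H_*\times\prod_{g\ne*}H_g$. We define two families on $G_0\times H$, writing $y_0$ for the coordinate in $G_0$.

If the $\Z_P$ coordinate lies in $X_g$, then $f^1$ is $b^g$ for $y_0\equiv1\pmod{10}$ and $a^g$ for $y_0\equiv2\pmod{10}$. If $y_0$ is a non-zero square modulo $p$, then $f^2$ is $b^*$ for $y_0\equiv3\pmod{10}$ and $1_{[0,\infty)}a^*$ for $y_0\equiv4\pmod{10}$. All other paths are zero. The characters of $H$ that occur lie in
\[ \Xi=\Xi_*\cup\bigcup_{g\ne*}\big(\hat\Z_P\times\Xi_g\big), \]
and only $\xi=0$ is common to the two families. For $\gamma\in\hat G_0$ put
\[ h^r_\xi(\gamma,t)=2\Re\big(i\tilde f^r((\gamma,\xi),t)\big),\qquad h_\xi=h^1_\xi+h^2_\xi\quad(\xi\ne0),\qquad h_0=h_0^1+\tfrac12h_0^2. \]

Apply Lemma~\ref{lem:split} with $\kappa=0$ and $\omega$ a sufficiently large fixed power of $1/\Lambda$. In $\Z_{q'}$ let $u^*=u\cup-u$, and let $u^+$ be the union of the $\pm u_x$ with $\pi_x=1$. Given an odd map $\iota:u^*\to H$, let $v_\xi$ equal $\bar\xi\circ\iota$ on $u^+$ if $\xi\in\Xi_*\setminus\{0\}$, and on $u^*$ for the other $\xi\in\Xi$. Extend it by zero. Since $v_\xi(-y)=\overline{v_\xi(y)}$, each $\hat v_\xi$ is real. We can make these transforms concentrated, with almost disjoint supports.

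\begin{lemma}\label{lem:embed}
There is an odd map $\iota$ such that, for all distinct $\xi,\xi'\in\Xi$,
\[ \sum_j|\hat v_\xi(j)\hat v_{\xi'}(j)|\le\Lambda^{-30},\qquad\sum_j|\hat v_\xi(j)|\le\Lambda^{-30}\sqrt{q'}. \]
\end{lemma}

\begin{proof}
Write $H=\prod_{i\le r}\Z_{n_i}$, and let $\iota_0:(\R/\Z)^r\to H$ round each $n_i\theta_i$ to the nearest integer. Choose $\lambda\in\Z_{q'}^r$ and $z_x\in H$ independently and uniformly. For $y\in u_x$ put $\iota(\pm y)=\pm(\iota_0(\lambda y/q')+z_x)$. There are no ties in the rounding, since $q'$ is odd. Hence
\[ v_\xi(y)=k_\xi(y)\,\phi_\xi(\lambda y/q'),\qquad\phi_\xi=\bar\xi\circ\iota_0, \]
where $k_\xi$ is $\bar\xi(\pm z_x)$ or zero on $\pm u_x$. For $\xi\ne0$, orthogonality and Lemma~\ref{lem:split} give $\E\sum_j|\hat k_\xi(j)|\ls\omega\sqrt q$. For $\xi=0$ the sum is $O(\log q)$. Fix the $z_x$ so that all these sums are $O(\Lambda\sqrt{\omega q})$.

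The function $\phi_\xi$ depends on $O(\log\Lambda)$ coordinates. In the $i$th, its Fourier coefficients are supported on one class modulo $n_i$, which determines $\xi_i$, and are $O(\min(1,n_i/|l|))$ at frequency $l$. So the $3/2$ powers of the moduli of all its coefficients sum to $\Lambda^{O(1)}$. Keeping only the large coefficients, we write $\phi_\xi=\phi'_\xi+\phi''_\xi$, where $\|\phi''_\xi\|_2\le\Lambda^{-40}$, and both the degree and the absolute coefficient sum of $\phi'_\xi$ are at most $\Lambda^C$. Here $C$ does not depend on $\omega$.

For $y\ne0$, the point $\lambda y/q'$ is uniform on a grid of mesh $1/q'\le\omega^2$. Comparing with the integral gives $\E_{\lambda,y}|\phi''_\xi(\lambda y/q')|^2\ls\Lambda^{-80}$. Each frequency $l$ of $\phi'_\xi$ translates $\hat k_\xi$ by $\lambda\cdot l$. Frequencies $l,l'$ belonging to distinct $\xi,\xi'$ are distinct modulo $q'$, so $\lambda\cdot(l-l')$ is uniform. Using Cauchy--Schwarz for the terms containing $\phi''$, we get
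\[ \E\sum_j|\hat v_\xi\hat v_{\xi'}|+\frac1{\sqrt{q'}}\,\E\sum_j|\hat v_\xi|\ls\Lambda^{-40}+\Lambda^{O(1)}\sqrt\omega\ls\Lambda^{-40}. \]
As $|\Xi|\le\Lambda$, Markov's inequality finishes the proof.
\end{proof}

Let $K=10pq'$, and identify $\Z_K$ with $G_0\times\Z_{q'}$. Pull back $f^1$ by $\iota$ on $u^*$ and $f^2$ on $u^+$. Fill the classes $-1,\dots,-4$ modulo $10$ by reflection. We obtain a symmetric $\{0,1\}$-valued family $f$, vanishing on the classes divisible by $10$. At the character $(\gamma,j)$ its function $h=i\tilde f$ is
\begin{equation}\label{eq:h}
h(\gamma,j,t)=\sum_{\xi\in\Xi}\hat v_\xi(j)h_\xi(\gamma,t)+s(\gamma,j,t),\qquad s=\frac{\Pi(2\pi j/q')}{2q'}\,h^2_0(\gamma,t).
\end{equation}
Since $\hat v_0(0)\ge1/5$, Lemma~\ref{lem:embed} gives $|\hat v_\xi(0)|\le5\Lambda^{-30}$ for $\xi\ne0$. Also $h_0^2=O(1)$. By \eqref{eq:target} and \eqref{eq:mean},
\begin{equation}\label{eq:zero}
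|h(0,0,t)|\ge B'/25-O(1)\qquad(|t|\le1,\ t\notin\cW_0).
\end{equation}
The paths of $f^1$ have mean integral $O(\sum_g\alpha_\nu(T_\nu+n_g/J))=O_B(m)$. The bound on $\hat v_\xi(0)$ shows that this persists after pulling back. The paths of $f^2$ are supported in $[-2m,2m]$. Thus
\begin{equation}\label{eq:mass}
\E_y\int f_y=O_B(m).
\end{equation}

\subsection{Four corrections}
We now add small non-negative paths so as to bound $h$ from below at every non-zero character. If $w$ is a real odd function on $\Z_K$ and $\varphi(s)=(1-s/m)1_{[0,m]}(s)$, then
\[ w(y)_+\varphi(s)+w(y)_-\varphi(-s) \]
is a non-negative symmetric family. Adding it changes $h$ by $i\hat w+O(\|w\|_\infty/(m|t|))$. We call this \emph{adding the pattern} $w$. We put $\cW_0$ and $[-K^2/m,K^2/m]$ into $\cW$. Outside $\cW$ the error term will then be $O(K^{-2})$, and we absorb it into $s$.

\emph{First correction.} For a character $\xi=(\xi_P,\xi_g)$ with $\xi_g$ of type (III), put $\eps_\xi=|\hat1_{X_g}(\xi_P)|\eps_{\xi_g}$. Keep the bounds $\eps_\xi$ for type (III) characters of $H_*$, and put $\eps_\xi=0$ otherwise. Then $\sum\eps_\xi^2\le2J^{-2}$. As $|H|$ is odd, we can choose $c_\xi=-c_{-\xi}=\pm\eps_\xi$ so that the real odd pattern
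\[ -i|G_0|1_{y_0=0}\sum_\xi c_\xi v_\xi \]
is $O(p\sqrt L/J)$. Adding it replaces each $h_\xi$ in \eqref{eq:h} by $h_\xi+c_\xi$, which we again call $h_\xi$.

Suppose that $\xi$ is non-trivial on $H_g$, where $g=*$ is allowed. We claim that $h_\xi(\gamma,\cdot)$ now has constant weak sign on the $t$ that are generic for $g$. For types (I) and (III) this is clear. For type (II),
\[ h_\xi=\Re(c\zeta)r(t)+O(|c|r(t)/J), \]
where $\zeta^{30}=1$, and the constant $c$ is real or a real multiple of $1\pm i\sqrt p$. This uses the symmetry of $X_g$ and the value of the Gauss sum modulo $p$. No thirtieth root of unity is purely imaginary, so $|\Re(c\zeta)|\gtrsim|c|/\sqrt p$. The claim follows.

\emph{Second correction.} Put $\delta_\xi=D^{-1/3}$ for $\xi\in\hat\Z_P$, and $\delta_\xi=D^{-10}$ otherwise. We find functions $\sigma_{\gamma,\xi}:[-1,1]\to\{\pm1\}$, with $N_{\gamma,\xi}$ sign changes, such that
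\begin{equation}\label{eq:sigma}
\sigma_{\gamma,\xi}(t)h_\xi(\gamma,t)\ge-\delta_\xi,\qquad\sum_{\gamma,\xi}\delta_\xi(1+N_{\gamma,\xi})\le M^{-10}.
\end{equation}
The contribution of an index $g$ has second derivative $O(Mn_g^2)$. On an interval of length $1/n_g$ it is therefore within $\delta$ of a piecewise linear function with $O(\sqrt{M/\delta})$ pieces.

If $\xi\notin\hat\Z_P$, use the constant sign just found, except on the $O(M^4)$ intervals covering the non-generic $t$. There use the sign of the approximation. This gives $N_{\gamma,\xi}\le M^5\delta_\xi^{-1/2}$, for at most $D^4$ pairs $(\gamma,\xi)$.

If $\xi\in\hat\Z_P$, use Proposition~\ref{prop:noise}(3). Up to $O(D^{-2/5})$, the function $h_\xi$ is a constant plus one term for each $g$. That term is $O(J\rho^*(t))$ and obeys the same derivative bound. Approximate it to within $\delta_\xi/L^3$, using zero where it is this small. By \eqref{eq:cover}, the sign of the resulting sum has $N_{\gamma,\xi}\le M^5\delta_\xi^{-3/5}$. There are at most $M$ such pairs, and \eqref{eq:sigma} follows.

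Since $h_{-\xi}(-\gamma,-t)=-h_\xi(\gamma,t)$, we may give $\sigma$ the same symmetry for $t\ne0$. Extend $\sigma$ by zero. Convolving $-2i\delta_\xi\sigma_{\gamma,\xi}$ with the Fej\'er kernel of $\R$ gives the transform of a measure on $[-m,m]$ of total variation $O(L\delta_\xi(1+N_{\gamma,\xi}))$. Subtract its total mass, of modulus at most $2\delta_\xi$, spread uniformly on $[-m,m]$. Call the result $\lambda_{\gamma,\xi}$. At $(y_0,y)$ add the compactly supported primitive of
\[ \sum_{\gamma,\xi}\bar\gamma(y_0)v_\xi(y)\lambda_{\gamma,\xi}. \]
These paths form a real symmetric family with variations at most $M^{-9}$. Add $M^{-9}1_{[-m,m]}$ to each to make it non-negative, which affects only $h(0,0,t)$.

Put into $\cW$ all points within $L/m$ of a jump of some $\sigma_{\gamma,\xi}$. Elsewhere in $[-1,1]$, each $h_\xi$ has changed by $(2+o(1))\delta_\xi\sigma_{\gamma,\xi}$. So from now on
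\begin{equation}\label{eq:comp}
\Lambda^{-1}\le|h_\xi(\gamma,t)|\le\Lambda\qquad(|t|\le1,\ t\notin\cW).
\end{equation}

\emph{Third correction.} We next bound the term $s$ in \eqref{eq:h} from below. Outside $\cW$, Proposition~\ref{prop:noise}(3) gives $h_0^2(\gamma,t)=s_\gamma+O(1/J)$, where the constant $s_\gamma$ comes from the jump of $1_{[0,\infty)}a^*$ at the origin. The error contributes $o(\eta/\sqrt K)$ to $s$. If $\gamma$ is non-trivial on $\Z_p$, then
\[ s_\gamma=\frac1{10p}\Re\big(i\zeta(-1\pm i\sqrt p)\big),\qquad\zeta^5=1, \]
so the main part of $s$ has modulus $\asymp|\Pi(2\pi j/q')|/\sqrt{qK}$.

For each $j\ne0$ with $|\Pi(2\pi j/q')|\le\eta\sqrt q$, add $\pm C\eta/\sqrt K$ to $s$ for all $\gamma$, with signs odd in $j$ and $C$ large. This is done by a pattern supported on $y_0=0$. There are $O(L\eta q)$ such $j$, so for suitable signs the pattern is $O(L\eta^{3/2}\sqrt p)=O(L^{-3})$.

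Ten characters $\gamma$ are trivial on $\Z_p$. For each $j\ne0$, one of the eleven numbers $2\eta/\sqrt K,\dots,22\eta/\sqrt K$ differs by at least $\eta/\sqrt K$ from the moduli of all ten current main parts. Add it to these ten, with signs odd in $j$. The pattern needed is supported on $y_0\equiv0\pmod{10}$, and for suitable signs it is $O(\eta\sqrt{L/p})$. Now, outside $\cW$,
\begin{equation}\label{eq:flat}
|s|\le\Lambda/\sqrt{q'},\qquad|s|\gtrsim\eta/\sqrt K\quad\text{if }j\ne0.
\end{equation}

\emph{Fourth correction.} Let $b_j$ be the largest of the $|\hat v_\xi(j)|$, and let $b_j'$ be the second largest plus $1/\sqrt{q'}$. We use \eqref{eq:h}, \eqref{eq:comp} and \eqref{eq:flat}.

If $b_j\ge\Lambda^4b_j'$, as happens for $j=0$, one term dominates and $|h|\ge1/\sqrt{q'}$. If $b_j\le\Lambda^{-4}/\sqrt{q'}$, then $s$ dominates. For the remaining $j$ we have $|h|\le\Lambda^6b_j$, and Lemma~\ref{lem:embed} gives, summing over these $j$,
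\[ \sum b_j^2\le\Lambda^4\sum b_jb_j'\le2\Lambda^{-24}. \]
At these $j$ add $\pm2\Lambda^6b_j$ for all $\gamma$. For suitable signs, this is done by a pattern supported on $y_0=0$ and bounded by $\Lambda^{-4}$. We have reached
\begin{equation}\label{eq:good}
|h(\gamma,j,t)|\gtrsim\eta/\sqrt K\qquad\big((\gamma,j)\ne0,\ |t|\le1,\ t\notin\cW\big).
\end{equation}

\subsection{Rounding}
Let $e_y\ge0$ be the total path added at $y\in\Z_K$. It is supported in $[-m,m]$. Our estimates give
\[ \TV(e_y)\le1,\qquad\E_y\TV(e_y)\ls L^{-35},\qquad\TV(e_y)\le3M^{-9}\quad\text{if }10\nmid y. \]
In particular, \eqref{eq:zero} survives the corrections.

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
Decomposing its level sets into components writes $e_y$ as a mixture of indicators of intervals, of total weight $\TV(e_y)/2$. Recall that $f_y=0$ when $10\mid y$. Hence $(1-M^{-8})(f_y+e_y)$ is the mean of a random path which is either $f_y$, or zero, or the indicator of a subinterval of $[-m,m]$. Its transform has variance $O(M^{-6}+\TV(e_y))$.

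Make these choices independently for the pairs $\{y,-y\}$, preserving symmetry, and set the paths at $0,\pm1,K/2$ to zero. By Fact~\ref{fact:B}, for some outcome the new function $h$ differs from $1-M^{-8}$ times the corrected one by
\[ O\big(L^{-17}/\sqrt K+LM/K\big)=o(\eta/\sqrt K), \]
at every character and every $|t|\le1$. So \eqref{eq:zero}, \eqref{eq:mass} and \eqref{eq:good} still hold. Since $K\ge M^{100}$, the proposition follows from \eqref{eq:disc}, provided $B'$ is a large enough multiple of $B$.
\end{proof}

\section{Proofs of main theorems}\label{sec:final}

We count zeros with the following consequence of Jensen's formula, proved in the appendix.

\begin{fact}\label{fact:J}
Let $f$ be a trigonometric polynomial of degree at most $n$, and let $x_0$ be a point of a closed interval $I$ with $f(x_0)\ne0$. Then $f$ has at most $3n|I|+\log_2(\|f\|_\infty/|f(x_0)|)$ zeros in $I$.
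\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
Take $K,F,\cW,\cW_0$ from Proposition~\ref{prop:poles}, with $10B$ in place of $B$. Then take $P,\theta_1$ from Proposition~\ref{prop:away}, with $J=\lceil K^{10}(1+m|\cW|)^2\rceil$. Let $r$ be a uniform integer in $[0,m/K]$. For $x=2\pi j/K+t$ with $|t|\le\pi/K$, put
\[ V(x)=2\sum_{l=0}^r\cos((1+lK)x)=\frac{\sin(x+(r+\frac12)Kt)-\sin(x-Kt/2)}{\sin(Kt/2)}. \]
Define $2g(x)=F(x)+P(Kx)+V(x)$. The three terms use different classes modulo $K$, so $g=f_S$ for a set $S$ of the required size and range.

Discard the $x$ for which $Kx$ is exceptional in Proposition~\ref{prop:away}. They have measure at most $1/m$. Note that $|tV|\le2\pi/K$. If $|Kt|\ge\theta_1$, then $|2tg|\ge J/K-K-1$, so $x\notin\cE_{2B}(g)$. If $|Kt|<\theta_1$, then $|t|\le1/J$ and $|tP(Kx)|\le1/J$. Proposition~\ref{prop:poles} now shows that $x\notin\cE_{2B}(g)$, unless $j\equiv0$ and $t\in\cW_0$, or $j\not\equiv0$ and $t\in\cW$.

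In the last case $|\sin(x/2)|\ge1/K$. So $x\in\cE_{2B}(g)$ confines $\sin(x+(r+\frac12)Kt)$ to an interval of length $O(BK^2|t|)$ not depending on $r$. This confines the angle to two arcs of length $O(K\sqrt{B|t|})$, which has probability $O(K\sqrt{B|t|}\,(1+1/(m|t|)))$. Integrating over $t\in\cW$ with $|t|\le1/J$, and summing over $j$, gives expected measure
\[ O\big(K^2\sqrt{B/J}\,(|\cW|+1/m)\big)\le1/m. \]
Fix $r$ so that $|\cE_{2B}(g)|=O(1/m)$.

We have also covered $\cE_{2B}(g)$ by at most $L^C$ open intervals of total length at most $L^C/m$. Merge those that overlap. At their endpoints, the trigonometric polynomial $g(x)^2\sin^2(x/2)-B^2$ is at least $1$. Its degree is at most $mL^C$, so by Fact~\ref{fact:J} it has polylogarithmically many zeros. Hence $\cE_B(g)$ has polylogarithmically many components.
\end{proof}

Suppose now that $g$ is given by Theorem~\ref{thm:env}, and that $\deg g\le n$. Let $p$ be a trigonometric polynomial of degree at most $n$ with $\|p\|_\infty=O_B(n)$ and $|p(x)\sin(x/2)|\le B-1$. Then $|p-g|\ge1$ outside $\cE_B(g)$ and on its boundary. Applying Fact~\ref{fact:J} to each component gives
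\begin{equation}\label{eq:count}
Z(p-g)=O_B\big(n/m+(\log m)^C\log n\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, apply Theorem~\ref{thm:env} with $B=2$ and with $m'=\lfloor c\min(m,N/(\log N)^C)\rfloor$ in place of $m$. If $N$ or $m'$ is bounded, the set $A=\{1,\dots,N\}$ already suffices. Otherwise, for small $c$, we have $|S|\le m$ and $S\subseteq[1,N]$. Put $n=N+|S|$ and $A=\{1,\dots,n\}\setminus S$, and use \eqref{eq:count} with $p=D_n-1$.

For the lower bound let $n=N+m$. Any admissible $A$ satisfies
\[ \Big|f_A(x)-\frac{\sin((n+\frac12)x)}{2\sin(x/2)}\Big|\le m+\frac12. \]
So $f_A$ alternates in sign at the points $(l+\frac12)\pi/(n+\frac12)$ in $(0,1/(m+1))$. This gives at least $n/(\pi(m+1))-2$ zeros. There is always at least one zero, since $f_A$ has mean zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The upper bound is trivial for bounded $m$. Otherwise use \eqref{eq:count} with $p=D_n$ and with $\lfloor m/(\log m)^C\rfloor$ in place of $m$, noting that $\log n\le\log m+n/m$.

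The previous proof gives $Z(f)\ge cn/m-2$ for $f\in\cF_{n,m}$. It remains to show $Z(f)\gtrsim\log n$. Fix a smooth non-zero bump $0\le\phi\le1$ supported in $[1,2]$. The coefficients of $f$ equal $1$ on $(n/2,n]$, so for $1/n\le t\le1/2$,
\[ \int f(x)\phi(x/t)e^{-inx}dx=\frac12\int\frac{\phi(x/t)}{1-e^{-ix}}\,dx+O\Big(\frac1{nt}\Big). \]
Hence $\int_t^{2t}|f|\gtrsim1$ for $C/n\le t\le1/2$. Suppose that $f$ has no zero in $[x_1,x_2]\subseteq[C/n,1]$, where $x_2\ge8x_1$. With $\psi$ as in Section~\ref{sec:poles}, the Fourier coefficients of $\psi(x/x_2)-\psi(x/2x_1)\ge0$ have bounded absolute sum. Testing $f$ against this function gives $\int_{2x_1}^{x_2/2}|f|=O(1)$. So $x_2/x_1=O(1)$, and $f$ has $\gtrsim\log n$ zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We may assume that $n$ is large. Take $m=\lfloor n/(\log n)^C\rfloor$. The polynomial $\beta D_n+(\alpha-\beta)g$ has coefficients in $\{\alpha,\beta\}$, and \eqref{eq:count} applies to it with $B=1+|\beta|/|\alpha-\beta|$. For the last assertion take $B=2$ and apply \eqref{eq:count} to $\sum_{|k|\le n}e^{ikx}-4g(x)$. Multiplied by $e^{inx}$, this is a reciprocal polynomial in $e^{ix}$ of degree $2n$ with coefficients $\pm1$.
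\end{proof}

\begin{thebibliography}{99}
\bibitem{BBMST} P.~Balister, B.~Bollob\'as, R.~Morris, J.~Sahasrabudhe and M.~Tiba. Flat Littlewood polynomials exist. \emph{Ann. of Math.}, 192:977--1004, 2020.
\bibitem{Bed2} B.~Bedert. On the zeros of reciprocal Littlewood polynomials. arXiv:2312.04454.
\bibitem{Bed} B.~Bedert. An improved lower bound for a problem of Littlewood on the zeros of cosine polynomials. arXiv:2407.16075.
\bibitem{BK} A.~S. Belov and S.~V. Konyagin. An estimate of the free term of a non-negative trigonometric polynomial with integer coefficients. \emph{Izv. Math.}, 60:1123--1182, 1996.
\bibitem{BEFL} P.~Borwein, T.~Erd\'elyi, R.~Ferguson and R.~Lockhart. On the zeros of cosine polynomials: solution to a problem of Littlewood. \emph{Ann. of Math.}, 167:1109--1117, 2008.
\bibitem{Erd} T.~Erd\'elyi. The number of unimodular zeros of self-reciprocal polynomials with coefficients in a finite set. \emph{Acta Arith.}, 176:177--200, 2016.
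\bibitem{JS} T.~Ju\v{s}kevi\v{c}ius and J.~Sahasrabudhe. Cosine polynomials with few zeros. \emph{Bull. London Math. Soc.}, 53:877--892, 2021.
\bibitem{Kon} S.~V. Konyagin. On zeros of sums of cosines. \emph{Math. Notes}, 108:538--541, 2020.
\bibitem{Lit} J.~E. Littlewood. \emph{Some Problems in Real and Complex Analysis}. Heath, Lexington, 1968.
\bibitem{Odl} A.~M. Odlyzko. Minima of cosine sums and maxima of polynomials on the unit circle. \emph{J. London Math. Soc.}, 26:412--420, 1982.
\bibitem{OAI} OpenAI. Ultraflat real Littlewood polynomials. Preprint, 5 October 2026, \url{https://github.com/openai/math}.
\bibitem{Rud} W.~Rudin. Some theorems on Fourier coefficients. \emph{Proc. Amer. Math. Soc.}, 10:855--859, 1959.
\bibitem{Sah} J.~Sahasrabudhe. Counting zeros of cosine polynomials: on a problem of Littlewood. \emph{Adv. Math.}, 343:495--521, 2019.
\end{thebibliography}

\section{Appendix}

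\begin{proof}[Proof of Fact~\ref{fact:B}]
Apply Bernstein's inequality to the real and imaginary parts at each point of an $m^{-6}$-net of $T$, and take a union bound. Between a point of $T$ and a nearest point of the net, the centred sum changes by $O(b)$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:J}]
On the disc of radius $2|I|$ about $x_0$ we have $|f|\le e^{2n|I|}\|f\|_\infty$. Every zero in $I$ contributes at least $\log2$ to Jensen's formula for this disc.
\end{proof}

\end{document}
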